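\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\lra}{\longrightarrow}

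\title[Miller--Morita--Mumford classes of aspherical manifolds]{Algebraic independence of Miller--Morita--Mumford classes for aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in each even dimension $d \geq 6$ the generalised Miller--Morita--Mumford classes satisfy no polynomial relation on topological bundles with closed connected aspherical fibres, and hence none in the cohomology of outer automorphism groups. We also obtain, in each fibre dimension $d\geq 5$, a topological bundle of closed smoothable aspherical manifolds no finite cover of which is homotopy equivalent to a smooth bundle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi : E \to B$ be an oriented fibre bundle whose fibre is a closed topological manifold $M$ of dimension $d$. Its vertical tangent microbundle $T_vE$ has an Euler class $e$ and rational Pontrjagin classes $p_i$, so a monomial $c$ of degree $k$ in these classes determines
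$$\kappa_c(\pi) := \pi_!(c(T_vE)) \in H^{k-d}(B;\bQ).$$
These are the generalised Miller--Morita--Mumford classes, or MMM-classes, which Ebert and Randal-Williams \cite{ERW} extended from smooth bundles to topological bundles and to smooth block bundles. Cohomology has rational coefficients unless we say otherwise.

When $\pi$ is smooth, $T_vE$ is a vector bundle, and so
\begin{equation}\label{eq:classical}
p_i = 0 \text{ if } 2i > d, \qquad\qquad p_n = e^2 \text{ if } d=2n.
\end{equation}
It is shown in \cite{ERW} that the first relation fails for block bundles, and the topological case is left open there. Weiss \cite{Weiss} proved that both relations fail for topological bundles. Galatius and Randal-Williams \cite{GRW23} then showed that $e, p_1, p_2, \ldots$ are algebraically independent in $H^*(BSTOP(2n))$ for $2n \geq 6$, and Krannich and Kupers \cite{KK} that each $p_i$ is detected over a sphere. All of these results exploit the freedom which surgery theory offers for highly-connected manifolds or for lens spaces.

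For aspherical manifolds the Borel conjecture predicts that there is no such freedom. Accordingly, under standard conjectures on $\pi_1(M)$, Hebestreit, Land, L\"uck and Randal-Williams \cite{HLLRW} proved that the rational MMM-classes of positive degree vanish if $M$ is aspherical and the monodromy is homotopically trivial (see also \cite{BFJ}, and \cite{Bus} for the failure of this modulo 2). They note that products of surface bundles give some non-zero classes when monodromy is allowed, but those bundles are smooth and obey \eqref{eq:classical}. We show that once monodromy is allowed, asphericity imposes no relations at all.

\begin{MainThm}\label{thm:A}
Let $d \geq 6$ be even, and let $P$ be a non-zero rational polynomial in variables $\kappa_c$, indexed by the monomials $c$ in $e, p_1, p_2, \ldots$ of degree at least $d$. Then there is an oriented topological fibre bundle $M^d \to E \overset{\pi}\to B$, in which $M$, $E$ and $B$ are closed, connected, smoothable and aspherical, such that
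$$P(\kappa_c(\pi)) \neq 0 \in H^*(B;\bQ).$$
\end{MainThm}

This contains the independence theorem of \cite{GRW23} quoted above. The proof uses neither the surgery exact sequence, nor embedding calculus, nor finiteness theorems for $BTOP(d)$. For smooth bundles with arbitrary fibres, and $c$ taken in $H^*(BSO(d))$, algebraic independence is due to Ebert \cite{Ebert} and to Galatius and Randal-Williams \cite{GRW14}.

For surfaces, the theorem of Miller \cite{Miller} and Morita \cite{Morita} says that the MMM-classes are algebraically independent in the cohomology of the groups $\Out^+(\pi_1(\Sigma_g))$, as $g$ varies. Theorem \ref{thm:A} may be put in the same form. Write $\widetilde{\Homeo}{}^+(M)$ for the group of orientation-preserving block homeomorphisms, on whose classifying space the $\kappa_c$ are defined by \cite{HLLRW}.

\begin{MainThm}\label{thm:B}
In Theorem \ref{thm:A} we may arrange that $B\widetilde{\Homeo}{}^+(M) \to B\Out^+(\pi_1(M))$ is a weak equivalence. Hence, with the product taken over the closed oriented aspherical $d$-manifolds having this property, the homomorphism
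$$\bQ[\,\kappa_c \mid \deg(c) \geq d\,] \lra \prod_M H^*(\Out^+(\pi_1(M));\bQ)$$
is injective.
\end{MainThm}

Taking $P = \kappa_{p_i}$ with $2i>d$ gives an aspherical manifold $M$ such that, for any smooth structure, $B\Diff^+(M) \to B\Out^+(\pi_1(M))$ is not injective on rational cohomology. This map therefore has no section, even over a subgroup of finite index. For surfaces of genus at least two it is an equivalence \cite{EE}.

The same classes obstruct fibring. Whether a map to an aspherical manifold is homotopic to an approximate fibration or to a block bundle is studied in \cite{FLS}. The obstruction that we find lies between topological and smooth fibre bundles, and as it is rational it survives in every finite cover.

\begin{MainThm}\label{thm:C}
For each $d \geq 5$ there is a topological fibre bundle $M^d \to E \to B$ of closed, connected, smoothable, aspherical manifolds with the following property. If $G \leq \pi_1(E)$ has finite index and $\Gamma$ is its image in $\pi_1(B)$, then $G \to \Gamma$ is not induced by any smooth fibre bundle between closed aspherical manifolds.
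\end{MainThm}

We do not know whether Theorem \ref{thm:A} holds for $d=4$, nor whether any rational MMM-class can be non-zero for an aspherical fibre of odd dimension.

\subsection{Method}

The cone on a Seifert homology 3-sphere carries a circle action, and becomes a manifold after multiplying by $\bR$. In Section \ref{sec:cones} we compute its equivariant Pontrjagin classes and find that they are independent. The idea of reading off such classes at a cone point from the family signature theorem is taken from \cite{GRW23}, where it is applied to finite cyclic groups. A circle cannot act with a fixed point on a closed aspherical manifold, so we imitate the rotation by the tangent line at a moving point of a surface. The cones arise in covers of $\Sigma \times \Sigma$ branched along several curves through one point. We show in Section \ref{sec:ramified} that these covers are aspherical, and in Sections \ref{sec:towers} and \ref{sec:bundles} we put them into families using Morita's iteration \cite{Morita} of the Atiyah--Kodaira construction.

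\section{Cones on Seifert spheres have independent Pontrjagin classes}\label{sec:cones}

Fix $m \geq 3$ and let $\zeta = e^{2\pi i/m}$. For a tuple $a = (a_1, \ldots, a_m)$ of pairwise coprime integers greater than 1, put $A_0=1$, $A_j = a_1 \cdots a_j$, $A = A_m$, and
$$V = V(a) := \{(x,y,z_1, \ldots, z_m) \in \bC^{m+2} \mid z_j^{a_j} = y - \zeta^j x \text{ for all } j\}.$$
The circle acts on $V$, with weight $A$ on $x$ and $y$ and weight $A/a_j$ on $z_j$. The projection $V \to \bC^2$ is the quotient by the subgroup of order $A$. The space $V$ is the open cone on the Seifert fibred integral homology sphere $\Sigma(a_1, \ldots, a_m)$, whose exceptional orbits are given by $z_j=0$ \cite{NR}. By the double suspension theorem of Cannon and Edwards \cite{Cannon}, $V \times \bR$ is a topological manifold.

The Borel construction of $V$ therefore has an Euler class $e(V) \in H^4(BS^1)$, coming from the Thom class of $(V, V \setminus 0)$, and Pontrjagin classes $p_i(V) \in H^{4i}(BS^1)$, defined to be those of the microbundle $V \times \bR$. If $W$ is an oriented vector bundle of positive rank, then $V \oplus W$ is a microbundle with $e(V \oplus W) = e(V)e(W)$ and $p(V \oplus W) = p(V)p(W)$.

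Let $\tau \in H^2(BS^1)$ be the standard generator. The map $V \to \bC^2$ has degree $A$ and $e(\bC^2) = A^2\tau^2$, so $e(V) = A\tau^2$.

\begin{definition}
The tuple $a$ is \emph{admissible} if $a_j = n_j A_{j-1}+1$ for integers $n_j \geq 1$. It is \emph{even} if in addition each $n_j$ is even.
\end{definition}

\begin{proposition}\label{prop:L}
If $a$ is admissible then the total Hirzebruch class of $V$ is given by
\begin{equation}\label{eq:L}
\frac{\cL(V)}{e(V)} = \coth^2\tau + \sum_{j=1}^m \coth(A_{j-1}\tau)\big(\coth(a_j \tau) - \coth\tau\big).
\end{equation}
\end{proposition}

\begin{proof}
We complete the closed cone to a closed oriented $S^1$-space $Z$, smooth away from the cone point. Write $\bC_k$ for the representation of weight $k$.

Near the $j$th exceptional orbit, $V$ is modelled on $(\bC_{a_j} \setminus 0) \times \bC_{A/a_j}$. Multiplying the second coordinate by a power of the first changes its weight by a multiple of $a_j$. As $a_k \equiv 1 \bmod a_j$ for $k>j$, we may take this weight to be $A_{j-1}$. Inverting the first coordinate, we attach an equivariant 2-handle along the orbit, whose centre is a fixed point with weights $(-a_j, A_{j-1})$. The new boundary contains an orbit modelled on $(\bC_{A_{j-1}} \setminus 0) \times \bC_{-a_j}$. Since $-a_j \equiv -1 \bmod A_{j-1}$, we may attach a second handle along it in the same way, whose centre has weights $(-A_{j-1},-1)$. Having done this for each $j$, the boundary is a principal circle bundle over $S^2$. We form $Z$ by attaching the associated disc bundle. Its zero section is a fixed sphere $S_0$, which we orient so that the normal weight is $1$.

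The localisation formula \cite{AB} needs only Thom isomorphisms at the fixed set, so it applies to $Z$. Integrating the class $1$ gives
$$\frac1A + \sum_{j=1}^m \Big(\frac{1}{A_{j-1}} - \frac{1}{A_j}\Big) - S_0 \cdot S_0 = 0,$$
so $S_0 \cdot S_0 = 1$. For each $j$ there is a chain of two invariant spheres running from $S_0$ through the two fixed points. From the weights, its intersection matrix is $\left(\begin{smallmatrix} A_{j-1} & 1 \\ 1 & -n_j\end{smallmatrix}\right)$, which is nondegenerate of signature zero. The projection of $S_0$ to the orthogonal complement of these chains has square $1 - \sum_j n_j/a_j = 1/A>0$. Counting handles gives $b_2(Z) \leq 2m+1$, so $\sign(Z)=1$.

Now $Z \times \bC\bP^2$ is a closed topological manifold and $BS^1$ is simply-connected. By the family signature theorem for topological bundles \cite{RW}, the fibre integral of the vertical $\cL$-class of its Borel construction is the constant $\sign(Z \times \bC\bP^2)$. So the equivariant $\cL$-class of $Z \times \bR$ integrates to $1$ over $Z$, and localisation gives
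$$1 = \frac{\cL(V)}{e(V)} + \sum_{j=1}^m \coth(A_{j-1}\tau)\big(\coth\tau - \coth(a_j\tau)\big) - \frac{1}{\sinh^2\tau}.$$
This rearranges to \eqref{eq:L}.
\end{proof}

\begin{remark}
For the cone on $\Sigma(2,3,7)$ the formula gives $e = 42\tau^2$, $p_1 = -83\tau^2$ and $p_2 = 2916\tau^4$. Already here $p_2 \neq e^2$.
\end{remark}

Put $t = A\tau$, the Euler class of either coordinate line of $\bC^2$. For a monomial $b$ in $e, p_1, p_2, \ldots$, where $e$ is given degree 4, write $2|b|$ for its degree and define a rational number $b(a)$ by
$$b(V(a)) = b(a)\, t^{|b|}.$$
For example $e(a) = 1/A$. Also put $s_k(a) = \sum_j a_j^{-k}$.

\begin{proposition}\label{prop:indep}
If $m = 4N+1$ then $e, p_1, \ldots, p_N, s_1, \ldots, s_N$ are algebraically independent as functions on the set of even $m$-tuples.
\end{proposition}

\begin{proof}
Write the right-hand side of \eqref{eq:L} as $\sum_{k \geq 0} \rho_k \tau^{2k-2}$. Each $\rho_k$ is a Laurent polynomial in the $a_j$, with $\rho_0 = e(a)$ and $\cL_k(a) = \rho_0^{2k-1}\rho_k$. Every initial segment of an even tuple can be continued in infinitely many ways, so the even tuples are Zariski dense in $(\bC^\times)^m$. It is therefore enough to show that
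$$(\rho_0, \ldots, \rho_N, s_1, \ldots, s_N) : (\bC^\times)^m \lra \bC^{2N+1}$$
is dominant.

Restrict to tuples $(w, u_1, u_1^{-1}, \ldots, u_{2N}, u_{2N}^{-1})$. Then $s_k = w^{-k} + \sum_i (u_i^k + u_i^{-k})$, and the right-hand side of \eqref{eq:L} is $\coth\tau\coth(w\tau) + \sum_i H(u_i)$, where
$$H(u) = \coth(w\tau)\big(\coth(u\tau) - \coth\tau\big) + \coth(wu\tau)\big(\coth(\tau/u) - \coth\tau\big).$$
In particular $\rho_0 = 1/w$. Write $\coth z = \sum_{k \geq 0} \beta_k z^{2k-1}$, where every $\beta_k$ is non-zero. For $k \geq 1$ the coefficient of $\tau^{2k-2}$ in $H(u)$ is a Laurent polynomial $h_k(u)$ with extreme terms $\beta_k w^{2k-1}u^{2k}$ and $\beta_k w^{-1}u^{-2k}$. So at $w=2$ the difference $h_k(u) - h_k(u^{-1})$ has degree exactly $2k$. It follows that the functions $1$, $h_k(u)$ and $u^k + u^{-k}$, for $1 \leq k \leq N$, are linearly independent. Hence so are the derivatives of the $2N$ non-constant ones, and there are points $u_1, \ldots, u_{2N}$ at which these derivatives form an invertible matrix. As $\rho_0$ depends only on $w$, the Jacobian is non-zero there.
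\end{proof}

\section{Ramified covers are aspherical}\label{sec:ramified}

That ramifying along a convex subset preserves non-positive curvature is a principle of Gromov \cite[\S 4.4]{Gromov}; see \cite{Allcock} for general results, and \cite{LP} for disjoint graphs in a product of surfaces. We need it for a singular space and for many branch loci through one point, so we give a proof.

\begin{definition}
A \emph{configuration} $(Z; D_1, \ldots, D_k)$ is a finite, connected, locally $\mathrm{CAT}(0)$, piecewise Euclidean simplicial complex $Z$ with non-empty locally convex subcomplexes $D_i$, satisfying the following condition. For $i \neq j$ the set $D_i \cap D_j$ is finite, and at each of its points every direction in $D_i$ makes an angle of at least $\pi/2$ with every direction in $D_j$.

A nondegenerate simplicial surjection $f : Z' \to Z$ of finite complexes is \emph{totally ramified along} $D$ if it is a covering map over $Z \setminus D$ and a homeomorphism over $D$. We give $Z'$ the pulled-back piecewise Euclidean metric, and identify $f^{-1}(D)$ with $D$.
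\end{definition}

\begin{proposition}\label{prop:ramified}
Let $(Z; D_1, \ldots, D_k)$ be a configuration and $f : Z' \to Z$ be totally ramified along $D_1$. Then
\begin{enumerate}[(i)]
\item $(Z'; f^{-1}(D_2), \ldots, f^{-1}(D_k))$ is a configuration, and
\item the kernel of $\pi_1(Z') \to \pi_1(Z)$ is free.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D=D_1$. Lifting edge paths shows that $Z'$ is connected. The rest of (i) is local, and $f$ is a local isometry away from $D$. So we may pass to tangent cones at a point $v \in D$, and suppose that $Z$ is $\mathrm{CAT}(0)$ and $D$ is convex. By \cite[II.5.5]{BH}, to see that $Z'$ is non-positively curved it suffices to show that it is uniquely geodesic. Let $x', y' \in Z'$ have images $x,y$, and note that $f$ preserves lengths of paths.

If $y \in D$ then the geodesic $[x,y]$ stays in $D$ once it has met it. So it has a unique lift starting at $x'$, and this is the unique geodesic from $x'$ to $y'$. Suppose then that $x,y \notin D$. A geodesic from $x'$ to $y'$ which misses $D$ projects to a local geodesic, and so to $[x,y]$. Any other geodesic has the same length, so also projects to $[x,y]$, and hence is the same lift.

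In the remaining case every geodesic from $x'$ to $y'$ is the lift of $[x,z] \cup [z,y]$, for a point $z \in D$ minimising $d(x,z) + d(z,y)$. If $z_0 \neq z_1$ are two such points, then the convex function $d(x,-)$ is affine on $[z_0,z_1]$. The $\mathrm{CAT}(0)$ inequality at the midpoint then forces $|d(x,z_0)-d(x,z_1)| = d(z_0,z_1)$. So we may suppose that $z_0 \in [x,z_1]$, and it follows that $z_1 \in [z_0,y]$. The two geodesics therefore coincide.

Now let $j \geq 2$, $v \in D \cap D_j$ and $x,y \in D_j$. The angle condition gives $d(x,z)^2 \geq d(x,v)^2 + d(v,z)^2$ for $z \in D$, and likewise for $y$, so the only minimising point is $v$. Thus the geodesic from $x'$ to $y'$ lies over either $[x,y]$ or $[x,v] \cup [v,y]$, and $f^{-1}(D_j)$ is convex. Finally, $f$ does not increase angles. This proves (i).

For (ii), let $\hat{f} : \hat{Z} \to \tilde{Z}$ be the pull-back of $f$ to the universal cover of $Z$, so that the kernel is $\pi_1(\hat{Z})$. The preimage $\tilde{D} \subset \tilde{Z}$ of $D$ is a locally finite disjoint union of closed convex sets. By the Stallings--Swan theorem \cite{Swan} it suffices to show that $H^2(\hat{Z};\cM)=0$ for every local system of abelian groups $\cM$. Put $\cF = \hat{f}_*\cM$, so that $H^*(\hat{Z};\cM) = H^*(\tilde{Z};\cF)$.

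Let $U \subset \tilde{Z}$ be open and convex, and meet at most one component of $\tilde{D}$. Lifting a geodesic contraction shows that $\hat{f}^{-1}(U)$ is contractible if $U$ meets $\tilde{D}$, and is a disjoint union of contractible sets otherwise. Fix $o \in \tilde{Z} \setminus \tilde{D}$ and let $B_s$ be the open ball of radius $s$ about it. If $d(o,x)=s$ and $U$ is a small ball about $x$, then
$$H^*(U;\cF) \lra H^*(U \cap B_s;\cF)$$
is an injection of groups concentrated in degree zero. It is an isomorphism unless $x$ is the point nearest to $o$ on some component of $\tilde{D}$. There are finitely many such points in each ball; call their distances from $o$ critical.

By the non-characteristic deformation lemma \cite[Prop.\ 2.7.2]{KaS}, the groups $H^*(B_s;\cF)$ do not change between critical radii. On passing a critical radius, the relative cohomology is a sum of local terms concentrated in degree 1. Hence $H^2(B_s;\cF)=0$ for all $s$, and the restriction maps between the groups $H^1(B_s;\cF)$ are onto. Milnor's exact sequence gives $H^2(\tilde{Z};\cF)=0$.
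\end{proof}

\begin{lemma}\label{lem:graphs}
Let $\Sigma \to \Sigma_0$ be an $m$-fold cyclic cover of a closed oriented surface of genus at least two, totally ramified over each branch point, and let $\gamma$ generate the deck group. Then $\Sigma \times \Sigma$, with the graphs of $\gamma, \gamma^2, \ldots, \gamma^m$, has the structure of a configuration.
\end{lemma}

\begin{proof}
Give $\Sigma_0$ a piecewise Euclidean metric with all cone angles at least $2\pi$ and with the branch points among the vertices, and pull it back to $\Sigma$. The product metric on $\Sigma \times \Sigma$ is locally $\mathrm{CAT}(0)$. The graphs of isometries are locally convex, and are subcomplexes of a suitable subdivision.

Two of the graphs meet only at points $(q,q)$ with $q$ fixed by $\gamma$. On the circle of directions at $q$, each non-trivial power of $\gamma$ moves every point by at least $2\pi$. The angle $\vartheta$ between directions $(\alpha, \gamma^i\alpha)$ and $(\beta, \gamma^j\beta)$ satisfies
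$$2\cos\vartheta = \cos\angle(\alpha,\beta) + \cos\angle(\gamma^i\alpha,\gamma^j\beta).$$
If $\gamma^i \neq \gamma^j$ then one of the two angles on the right is $\pi$, by the triangle inequality. So $\cos\vartheta \leq 0$.
\end{proof}

\section{Towers of surface bundles}\label{sec:towers}

A \emph{tower} is a sequence $E_n \to E_{n-1} \to \cdots \to E_0 = *$ of smooth oriented bundles $\pi_i : E_i \to E_{i-1}$ whose fibres are closed connected surfaces of genus at least two. Write $\psi_i$ for minus the vertical Euler class of $\pi_i$, and also for its pull-backs. All finite covers below are connected. A finite cover of $E_n$ is again the top of a tower, whose stages are finite covers of the $E_i$. On passing to it the $\psi_i$ pull back, and fibre integrals pull back up to a positive factor.

The group $\pi_1(E_n)$ is an iterated extension of surface groups, so is good in the sense of Serre \cite[I.2.6]{Serre}. That is,
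\begin{equation}\label{eq:good}
\begin{gathered}
\text{each class in $H^{>0}(E_n)$ with finite coefficients}\\
\text{vanishes on some finite cover.}
\end{gathered}
\end{equation}
We shall also use that if the class dual to a co-oriented submanifold of codimension 2 vanishes modulo $k$, then there is a $k$-fold cyclic cover totally ramified along it.

Morita's \emph{$m$-construction} \cite[\S 4]{Morita} lengthens a tower as follows. The bundle $E_n \times_{E_{n-1}} E_n \to E_n$ has a diagonal section $\Delta$, with normal Euler class $-\psi_n$. Pass to a finite cover of its total space on which $[\Delta]$ vanishes modulo $m$, and let $E_{n+1}$ be the $m$-fold cyclic cover ramified along the preimage of $\Delta$. This fibres over a finite cover of $E_n$, which we rename $E_n$. The deck group acts fibrewise, and its fixed set has normal Euler class $-\psi_n/m$.

By the Riemann--Hurwitz formula, $\psi_{n+1}$ is pulled back from $\psi' + (1-\frac1m)[\Delta]$, where $\psi'$ denotes $\psi_n$ on the second factor. We have $\psi'[\Delta] = \psi_n[\Delta] = -[\Delta]^2$, so the $j$th power of this class is $(\psi')^j + (1-m^{-j})\psi_n^{j-1}[\Delta]$. Therefore
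\begin{equation}\label{eq:recursion}
(\pi_{n+1})_!(\psi_{n+1}^j) = \epsilon\cdot(\pi_n)_!(\psi_n^j) + \epsilon'\cdot(1-m^{-j})\,\psi_n^{j-1}
\end{equation}
for all $j \geq 1$ and some $\epsilon, \epsilon'>0$. This form of equation persists in finite covers.

Call a tower \emph{positive} if it is obtained from a surface by $m$-constructions, with various $m \geq 2$, and finite covers. Write $\alpha \geq \beta$ if $\alpha - \beta$ is a non-negative combination of monomials in the $\psi_i$.

\begin{lemma}\label{lem:positive}
Let $E_{K+r}$ be a positive tower, with $K \geq 1$.
\begin{enumerate}[(i)]
\item If $j_{i+1} + \cdots + j_r \geq r-i$ for all $0 \leq i<r$, then the fibre integral of $\psi_{K+1}^{j_1} \cdots \psi_{K+r}^{j_r}$ to $E_K$ is $\geq \epsilon\,\psi_K^{j_1 + \cdots + j_r - r}$ for some $\epsilon>0$.
\item If $\alpha \in H^{2j}(E_K)$ has $\alpha \geq \epsilon\,\psi_K^j$, with $j \leq K$ and $\epsilon>0$, then $\alpha \neq 0$.
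\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:recursion} and induction, fibre integration preserves $\geq$, and $(\pi_{i+1})_!(\psi_{i+1}^j) \geq \epsilon\,\psi_i^{j-1}$ for $i,j \geq 1$. Applying this $r$ times gives (i). Applying it to $\alpha\,\psi_K^{K-j}$ shows that the integral of this class over $E_K$ is at least a positive multiple of $\int_{E_1}\psi_1>0$.
\end{proof}

\section{Aspherical bundles with Seifert singularities}\label{sec:bundles}

Fix integers $K \geq 1$, $r \geq 0$, $R \geq 1$ and $m \geq 3$. Take a positive tower of length $K+r$ and apply the $m$-construction to it. Write the result as
$$C \lra S \lra B,$$
where $B = E_K$, $S=E_{K+r}$ and $C = E_{K+r+1}$. Let $W$ be the vertical tangent bundle of $S \to B$, so that $e(W) = \pm\psi_{K+1} \cdots \psi_{K+r}$. Let $\gamma$ be the deck transformation of $C$ which acts by $\zeta$ on the normal bundle $\ell$ of the fixed set $\Fix$. We write
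$$t := -\psi_{K+r}/m \in H^2(S),$$
a class which pulls back to $e(\ell)$. Give the fibres of $C$ invariant complex structures which are linear in an invariant tubular neighbourhood of $\Fix$.

After passing to a finite cover of $S$, we may suppose that $\Fix$ consists of $\nu \geq 1$ sections, and that the bundle $C/\gamma \to S$ has trivial monodromy on $H^1(-;\bZ/R)$. As this bundle has a section, there is then a class $\eta \in H^1(C/\gamma;\bZ/R)$ which has order $R$ on each fibre.

Let $T = C \times_S C$, and let $D_j \subset T$ be the graph of $\gamma^j$, for $1 \leq j \leq m$. Any two of the $D_j$ meet transversely along the diagonal copy of $\Fix$, near which they are the lines $y = \zeta^jx$ in $\ell \oplus \ell$. The difference of the two pull-backs of $\eta$ defines an $R$-fold cover $T_1 \to T$ with connected fibres over $S$. This cover is trivial over $D = \bigcup_j D_j$, so the preimage of $D$ consists of disjoint copies $D^h = \bigcup_j D^h_j$, for $1 \leq h \leq R$.

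So far we have used only $K$, $r$, $R$ and $m$. Now choose even $m$-tuples $a^1, \ldots, a^R$. By \eqref{eq:good} there is a finite cover $T' \to T_1$ on which each $[D_j^h]$ vanishes modulo $a_j^h$. It fibres, with connected fibres, over a finite cover $S' \to B'$ of $S \to B$. Let $X$ be the fibre product over $T'$ of the $a_j^h$-fold cyclic covers ramified along the preimages of the $D_j^h$, and let $f : X \to T_1$ be the projection.

The bundle $C \to S$ is equivariantly locally trivial, so $T' \to S'$ is locally trivial together with all the branch loci. Hence $X \to S'$ is a fibre bundle. It is a smooth submersion away from the set $\Theta \subset X$ lying over the multiple points of the $D^h$. A component of $\Theta$ lying over $D^h$ is a finite cover of $S'$, and its neighbourhood is a bundle of cones $V(a^h)$. The structure group of this bundle consists of the homeomorphisms of $V(a^h)$ covering multiplication by unit scalars on $\bC^2$. This is exactly the circle of Section \ref{sec:cones}, and the class called $t$ there pulls back to the class called $t$ here.

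In particular $X \times \bR \to S'$ is a bundle of topological 5-manifolds. If $r \geq 1$ then the composite $X \to B'$ is a bundle of closed oriented topological manifolds of dimension $2r+4$.

\begin{proposition}\label{prop:geometry}
\leavevmode
\begin{enumerate}[(i)]
\item The fibres of $X \to S'$ are connected and aspherical, and have positive Euler characteristic.
\item The group $\pi_1(X)$ satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures with coefficients.
\item After pulling back to a finite cover of $S'$, the vertical tangent microbundle of $X \times \bR \to S'$ is stably a vector bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the fibre of $C \to S$. By Lemma \ref{lem:graphs} the fibre of $T' \to S'$, with the preimages of the $D_j^h$, is a configuration. We form the fibre product one factor at a time, and each step is totally ramified along the preimage of one $D_j^h$. By Proposition \ref{prop:ramified}(i) the fibre of $X$ is connected and locally $\mathrm{CAT}(0)$, so it is aspherical. Adding up over strata, its Euler characteristic is a positive multiple of
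$$\sum_{h=1}^R \Big[\chi(\Sigma)^2 + \big(\nu - \chi(\Sigma)\big)\sum_{j}\Big(1-\frac{1}{a_j^h}\Big) - \nu\Big(1 - \prod_j \frac{1}{a_j^h}\Big)\Big].$$
This is positive, as $\sum_j (1-q_j) \geq 1 - \prod_j q_j$ for $q_j \in [0,1]$.

As $S'$ is aspherical, each step has the same kernel on fundamental groups of total spaces as on fibres, and this kernel is free by Proposition \ref{prop:ramified}(ii). Also $T'$ is a tower. So $\pi_1(X)$ is obtained from the trivial group by successive extensions whose kernels are countable free groups or surface groups. The conjectures pass to subgroups. They also pass from a torsion-free quotient to the whole group, provided that they hold for the preimages of cyclic subgroups \cite{BFL}. Those preimages are free-by-cyclic groups or 3-manifold groups, or subgroups of these, and the conjectures hold for them by \cite[Theorem A]{BKW} and \cite{BFL}. This proves (ii).

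For (iii), the microbundle is a vector bundle over $X \setminus \Theta$. The obstructions to extending this structure stably over $X$ lie in
$$H^{k+1}(X, X \setminus \Theta;\pi_k(TOP/O)) \cong H^{k-3}(\Theta;\pi_k(TOP/O)),$$
where the coefficient groups are finite and $\pi_3(TOP/O) = \bZ/2$ \cite{KS}. For $k=3$ the obstruction on each component is the Rokhlin invariant of the link $\Sigma(a_1^h, \ldots, a_m^h)$ \cite{Sieb}. For an admissible tuple, $\Sigma(a_1, \ldots, a_j)$ is obtained from $\Sigma(a_1, \ldots, a_{j-1})$ by $\pm 1/n_j$-surgery on a regular fibre. Such a surgery changes the Rokhlin invariant by $n_j$ times the Arf invariant of the knot (see \cite{Sav} for both facts). Our tuples are even, so this obstruction vanishes. Passing to a finite cover we may suppose that $\Theta$ is a union of sections, and then the finitely many remaining obstructions can be killed in turn using \eqref{eq:good}.
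\end{proof}

We now compute the MMM-classes of $X \to B'$. For a monomial $c$ in $e, p_1, p_2, \ldots$ write
$$c(V \oplus W) = \sum_b b(V)\, c_b(W)$$
for its expansion by the Whitney formulas, the sum being over monomials $b$. Write $\int_{S/B}$ for fibre integration.

\begin{proposition}\label{prop:formula}
Suppose that $r \geq 1$ and that $c$ has degree at most $2N$. There is a polynomial $Q_c$ in $s_1, \ldots, s_N$, with coefficients in $H^*(B)$ and independent of the chosen tuples, with the following property. Put
\begin{equation}\label{eq:phi}
\varphi_c(a) := \nu\sum_{b \neq 1} b(a) \int_{S/B} t^{|b|-2}c_b(W) \;+\; Q_c(s_1(a), \ldots, s_N(a)).
\end{equation}
Then $\kappa_c(X \to B')$ is the pull-back of $\delta \cdot \sum_{h=1}^R \varphi_c(a^h)$, where $\delta$ is the degree of $f$ from a fibre of $X \to B'$ to a fibre of $T_1 \to B$.
\end{proposition}

\begin{proof}
Let $x, y \in H^2(T)$ be the vertical Euler classes of the two factors $C$. Write $c(x,y,W)$ for the value of $c$ on the sum of $W$ and two oriented plane bundles with Euler classes $x$ and $y$.

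The first projection $X \setminus \Theta \to C$ is a submersion, and the kernel of its derivative is a complex line bundle $\Lambda$. Near $\Theta$ it is associated to an equivariant line bundle on $V \setminus 0$. The link of $V$ is an integral homology 3-sphere, so this extends equivariantly over $V$. Thus $\Lambda$ extends over $X$. As $H^2(X) = H^2(X \setminus \Theta)$, the Riemann--Hurwitz formula gives
$$e(\Lambda) = f^*\Big(y - \sum_{h,j}\big(1 - 1/a_j^h\big)[D_j^h]\Big).$$
At the vertex of $V(a)$ the same formula, read equivariantly, gives $e(\Lambda) = (1-m+s_1(a))\,t$.

Let $\xi \to X$ be the sum of $W$, $\Lambda$, and the vertical tangent bundle of the first factor $C$. Over $X \setminus \Theta$ it is isomorphic to the vertical tangent bundle of $X \to B'$. We first integrate $c(\xi)$. As the $D^h$ are disjoint copies of $D$, and $T_1 \to T$ has degree $R$, we obtain the pull-back of
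\begin{equation}\label{eq:smoothterm}
\delta \sum_{h=1}^R \int_{T/B} c\Big(x,\; y - \sum_j \big(1-1/a_j^h\big)[D_j],\; W\Big).
\end{equation}
On each $D_j$ we have $y = x = [D_j]$. Hence a monomial of length $k$ in the $[D_j]$ equals $x^{k-1}[D_j]$ if it involves only the index $j$, and equals $x^{k-2}[\Fix]$ if it involves more than one index. So the $h$th integral in \eqref{eq:smoothterm} is a symmetric polynomial of degree at most $N$ in the $1/a_j^h$. It is therefore a fixed polynomial in $s_1(a^h), \ldots, s_N(a^h)$.

The isomorphism over $X \setminus \Theta$ gives a lift of $c(T_vX) - c(\xi)$ to $H^*(X, X \setminus \Theta) \cong H^{*-4}(\Theta)$, namely the difference class. Choose connections, and choose the isomorphism to be $S^1$-invariant near $\Theta$. Then near a component of $\Theta$ of type $a$, the two microbundles and the isomorphism are pulled back from the Borel construction of $V(a)$ over $BS^1 \times BSO(2r)$. There $e(V) = t^2/A$ is not a zero divisor, so the difference class is determined by its restriction to the vertex. As a class on $\Theta$ it is therefore
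$$A \sum_{b \neq 1}\big(b(a) - \bar{b}(a)\big)\,t^{|b|-2}c_b(W),$$
where $\bar{b}(a)t^{|b|}$ is the value of $b$ on the sum of two plane bundles with Euler classes $t$ and $(1-m+s_1(a))t$.

The map $f$ has local degree $A$ at such a point of $\Theta$, and the multiple locus of $D^h$ consists of $\nu$ sections. So the part of $\Theta$ over $D^h$ contributes
$$\delta\nu\sum_{b \neq 1}\big(b(a^h) - \bar{b}(a^h)\big)\int_{S/B}t^{|b|-2}c_b(W).$$
Since $\bar{b}(a)$ is a polynomial in $s_1(a)$, adding these contributions to \eqref{eq:smoothterm} gives the result.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Write $d = 2r+4$, so that $r \geq 1$. We may suppose that $P$ is non-constant, and homogeneous of some degree $2n$ for the cohomological grading. Write $P = \sum_k P_k$, where each monomial of $P_k$ is a product of $k$ variables, and choose $R \geq 1$ with $P_R \neq 0$. Choose $N$ such that every $c$ occurring in $P$ has degree at most $2N$. We apply Section \ref{sec:bundles} with these $r$ and $R$, with $m = 4N+1$, and with $K = \max(n,1)$.

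\begin{lemma}\label{lem:main}
There are even tuples $a^1, \ldots, a^R$ such that $P_R$ is non-zero at $\kappa_c = \sum_h \varphi_c(a^h)$.
\end{lemma}

\begin{proof}
Suppose not. Then $P_R(\sum_a k_a\varphi(a))=0$ whenever the $k_a$ are non-negative integers with sum $R$. A homogeneous polynomial of degree $R$ which vanishes at all such points is zero. So $P_R$ vanishes at every finite rational combination $\sum_a k_a\varphi(a)$.

By Proposition \ref{prop:indep}, the monomials in the functions $e, p_1, \ldots, p_N, s_1, \ldots, s_N$ are linearly independent. We may therefore choose the $k_a$ so that all the terms $Q_c$ cancel, while the finitely many relevant sums $\nu\sum_a k_a b(a)$ take arbitrary rational values $\lambda_b$. Hence $P_R$ vanishes, identically in the $\lambda_b$, at
\begin{equation}\label{eq:linear}
\kappa_c = \sum_{b \neq 1}\lambda_b\int_{S/B}t^{|b|-2}c_b(W).
\end{equation}

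Let $c = e^kp_I$, where $p_I$ is a monomial in the Pontrjagin classes of degree $4|I|$. The monomials $b$ which occur in \eqref{eq:linear} are $c$ itself, for which $c_b = e^k$, and certain $e^kp_J$ with $|J|<|I|$. Choose a total order on the monomials which refines the order by $|I|$, and use it to order products of the $\kappa_c$, and of the $\lambda_b$, lexicographically. Let $\kappa_{c_1} \cdots \kappa_{c_R}$ be the leading monomial of $P_R$. After the substitution \eqref{eq:linear}, the coefficient of $\lambda_{c_1} \cdots \lambda_{c_R}$ is a non-zero multiple of $\theta_{c_1} \cdots \theta_{c_R}$, where
$$\theta_{e^kp_I} := \int_{S/B}\psi_{K+r}^{2k+2|I|-2}\,(\psi_{K+1} \cdots \psi_{K+r})^k.$$

Lemma \ref{lem:positive}(i) applies to this integral. This is clear if $k \geq 1$. If $k=0$ it holds because $4|I| \geq d$, so that $2|I|-2 \geq r$. Hence $\theta_{c_1} \cdots \theta_{c_R} \geq \epsilon\,\psi_K^n$ for some $\epsilon>0$. By Lemma \ref{lem:positive}(ii) this product is non-zero, a contradiction.
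\end{proof}

Form $X$ using these tuples. Finite covers are injective on rational cohomology, so by Proposition \ref{prop:formula} the class $P_R$ is non-zero on $X \to B'$. Pull $X$ back to a finite cover of $S'$ as in Proposition \ref{prop:geometry}(iii). This only multiplies all the MMM-classes by one positive integer, so $P_R$ remains non-zero.

If we pull back further to a cover of $S'$ of degree $q$ on the fibres over $B'$, then $P$ takes the value $\sum_k q^kP_k$. This is non-zero for all but finitely many $q$. Arbitrarily large $q$ occur: apply \eqref{eq:good} to the reduction of $\psi_{K+r}$ modulo a large prime, which must then divide $q$.

Let $M \to E \to B$ be the resulting bundle. Both $M$ and $E$ fibre over towers, so they are connected and aspherical by Proposition \ref{prop:geometry}(i). By Proposition \ref{prop:geometry}(iii) their tangent microbundles are stably vector bundles. They have dimension at least 6, so they are smoothable \cite{KS}. This proves Theorem \ref{thm:A}.

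\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $M$ be the fibre just constructed. By Proposition \ref{prop:geometry}(i) we have $\chi(M) \neq 0$, so $\pi_1(M)$ has trivial centre \cite{Gottlieb}. The space of homotopy self-equivalences of $M$ is therefore weakly equivalent to the discrete group $\Out(\pi_1(M))$.

The group $\pi_1(M)$ satisfies the Farrell--Jones conjectures, being a subgroup of the group in Proposition \ref{prop:geometry}(ii). For a closed aspherical manifold of dimension at least 5, these conjectures imply that the map from block homeomorphisms to homotopy self-equivalences is a weak equivalence \cite{HLLRW}. This gives the first claim. The classes $\kappa_c$ defined in \cite{HLLRW} for topological block bundles restrict to those of \cite{ERW} on fibre bundles, so the second claim follows from Theorem \ref{thm:A}.
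\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Choose $i$ with $2i>d$, and apply Section \ref{sec:bundles} with $K = 2i$, $r=0$, $R=1$ and $m = 4i+1$. By Proposition \ref{prop:indep} there is an even tuple $a$ with $p_i(a) \neq 0$. Form $X$ using this tuple, pull it back as in Proposition \ref{prop:geometry}(iii), and call the base $B$. Let
$$\pi : E := X \times (S^1)^{d-4} \lra B.$$
By Proposition \ref{prop:geometry} this is a topological bundle of closed, connected, smoothable, aspherical manifolds. The class $p_i(T_vE)$ restricts to $p_i(a)t^{2i}$ on $\Theta$, which is non-zero by Lemma \ref{lem:positive}(ii).

Let $\tilde{E} \to \tilde{B}$ be the finite cover corresponding to $G \to \Gamma$, so that $p_i(T_v\tilde{E}) \neq 0$. Suppose that $G \to \Gamma$ is also induced by a smooth bundle $\pi' : E' \to B'$ between closed aspherical manifolds. Then there are homotopy equivalences $E' \simeq \tilde{E}$ and $B' \simeq \tilde{B}$ which commute with the projections up to homotopy. In particular the fibres of $\pi'$ have dimension $d$.

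The groups $G$ and $\Gamma$ satisfy the Farrell--Jones conjectures, by Proposition \ref{prop:geometry}(ii) and its proof, and all four manifolds have dimension at least 5. So the Borel conjecture holds for them \cite{BL}, and both homotopy equivalences are homotopic to homeomorphisms. By the topological invariance of rational Pontrjagin classes,
$$p(T_vE') = p(TE') \cdot (\pi')^*p(TB')^{-1}$$
corresponds to $p(T_v\tilde{E})$. But $T_vE'$ is a vector bundle of rank $d<2i$, so $p_i(T_vE')=0$, a contradiction.
\end{proof}

\begin{remark}
The statement about fundamental groups also holds with fibres of dimension 4. Omitting the torus, $X$ is still a closed smoothable aspherical manifold, and the argument applies to $\pi_1(X) \to \pi_1(B)$. The kernel is the fundamental group of a closed aspherical topological 4-manifold, obtained from the fibre of $X$ by replacing each cone with a contractible 4-manifold having the same boundary \cite{Freedman}.
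\end{remark}

\end{document}
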